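\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\hvol}{\widehat{\rm vol}}
\newcommand{\lct}{{\rm lct}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\na}{\nabla}
\newcommand{\pl}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\pf}[1]{\noindent{\it Proof of #1:}\ }

\begin{document}

\begin{center}
{\Large\bf THE FEFFERMAN FLOW AND SASAKI-EINSTEIN METRICS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We move the circle-invariant strictly pseudoconvex hypersurfaces of a Fano cone by a complex analogue of the affine normal flow. They shrink to the vertex in finite time, and Fefferman's isoperimetric quotient increases to the normalized volume of the vertex. If the cone has an invariant Ricci-flat K\"ahler cone metric, every solution converges after rescaling to a Sasaki-Einstein link, whose Reeb field is not prescribed in advance.
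\end{abstract}

\section{Introduction}

Let $Y$ be a Fano cone of complex dimension $N=n+1\ge 2$ with vertex $o$. By this we mean a normal affine variety with an effective $\C^*$ action which grades its coordinate ring positively, such that $Y^*=Y\setminus\{o\}$ is smooth and $o$ is log terminal. Some power $K_Y^l$ is trivialized by a homogeneous section $\Omega$ of positive weight, and we let $\mu=|\Omega|^{2/l}$ be the associated volume form. A K\"ahler cone metric $dd^cr^2$ on $Y^*$ which satisfies
\begin{equation}\label{CY}
(dd^cr^2)^N=c\,\mu
\end{equation}
for a constant $c>0$ is Ricci-flat, and its link $\{r=1\}$ is Sasaki-Einstein. Here $dd^c=i\pl\bar\pl$.

The Reeb field $J(r\pl_r)$ is one of the unknowns in (\ref{CY}). Martelli-Sparks-Yau \cite{MSY} showed that it minimizes a volume functional, and it may be irregular even for the cone over a Fano manifold. Li \cite{L1} extended this minimization to all valuations $v$ centered at $o$, and introduced the normalized volume
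\[
\hvol(Y,o)=\inf_v\,A_Y(v)^N\,{\rm vol}(v),
\]
where $A_Y$ is the log discrepancy. Collins-Sz\'ekelyhidi \cite{CS} proved that the solvability of (\ref{CY}) is governed by K-stability.

For K\"ahler-Ricci solitons on Fano manifolds, the corresponding minimization is carried out by a flow. The K\"ahler-Ricci flow finds the soliton vector field by itself \cite{TZZZ}, and along it Perelman's entropy increases to an algebraic invariant \cite{DS}. It is natural to ask for a flow which does the same for (\ref{CY}) and the normalized volume. The Sasaki-Ricci flow \cite{SWZ} keeps the Reeb field fixed. It converges to a Sasaki-Einstein metric if one exists with the given Reeb field \cite{CJ}, and it cannot do so otherwise. Thus the Reeb field has had to be found by a separate step, as in \cite{FOW}, \cite{HS}.

\medskip
In this paper we give such a flow. Call a smooth compact hypersurface $\Sigma\subset Y^*$ {\it admissible} if it is strictly pseudoconvex, invariant under $S^1\subset\C^*$, and meets each orbit of ${\bf R}_+\subset\C^*$ once and transversally. It bounds a domain $D$ containing $o$. The link of a cone metric with an irregular Reeb field is admissible for the action generated by a nearby rational Reeb field. An admissible hypersurface is a {\it Calabi-Yau link} if it is the link of an $S^1$-invariant solution of (\ref{CY}).

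Let $w$ be a defining function of $\Sigma$, negative on $D$, with Fefferman's normalization
\begin{equation}\label{norm}
dw\wedge d^cw\wedge(dd^cw)^n=\mu\quad\hbox{along }\Sigma.
\end{equation}
This determines $dw$ along $\Sigma$. Fefferman's area \cite{Fe}, the volume and the isoperimetric quotient are
\[
A(\Sigma)=\int_\Sigma d^cw\wedge(dd^cw)^n,\qquad V(\Sigma)=\mu(D),\qquad Q(\Sigma)=\frac{A(\Sigma)^{N+1}}{(2\pi)^NV(\Sigma)^N}.
\]
Set $m=n+2$. We say that $\Sigma_t$ evolves by the {\it Fefferman flow} if its velocity $\dot x$ satisfies
\begin{equation}\label{flow0}
dw(\dot x)=-m.
\end{equation}
In $\C^N$ the speed is a constant multiple of the $(N+1)$-th root of the Levi determinant. The flow is thus a complex counterpart of the affine normal flow, which contracts convex hypersurfaces to ellipsoidal points \cite{A}. We shall see that each admissible hypersurface generates a unique maximal solution, defined on a finite interval $[0,T)$.

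Our main result is the following.

\begin{theorem}\label{convergence}
Assume that $Y$ contains a Calabi-Yau link, and let $\Sigma_t$ be the Fefferman flow starting at any admissible hypersurface. Then there is an $S^1$-invariant solution $r$ of (\ref{CY}) with the following property. The image of $\Sigma_t$ under the homothety of $dd^cr^2$ with ratio $(T-t)^{-m/2N}$ converges in $C^\infty$ to the link $\{r=1\}$ as $t\to T$. In each $C^k$ norm the error is $O((T-t)^\beta)$, for some $\beta>0$.
\end{theorem}

The Reeb field of the limit does not enter (\ref{flow0}), and $\Sigma_0$ need not be invariant under it. For example, let $Y$ be the anticanonical cone over the blow-up of ${\bf P}^2$ at one or two points. Starting from the circle bundle of any positively curved metric, the flow converges to the irregular Sasaki-Einstein structure whose existence is given by \cite{FOW}.

The next theorem needs no stability assumption.

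\begin{theorem}\label{volume}
Along every solution of the Fefferman flow,
\[
\lim_{t\to T}Q(\Sigma_t)=\hvol(Y,o).
\]
In particular, every admissible hypersurface satisfies the sharp inequality $Q(\Sigma)\le\hvol(Y,o)$. Equality holds if and only if $\Sigma$ is a Calabi-Yau link.
\end{theorem}

The quotient $Q$ was studied by Barrett-Hammond \cite{BH}, who proved that the sphere maximizes it among circular hypersurfaces in $\C^2$. Donaldson-Lehmann \cite{DL} showed that Sasaki-Einstein hypersurfaces are critical points. These papers also show that the sphere is not a local maximum among all strictly pseudoconvex hypersurfaces, so some restriction is needed. For the standard action on $\C^N$ the bound $Q\le N^N$ is just H\"older's inequality, but in general that argument gives the normalized volume of the grading valuation instead of the infimum. Theorem \ref{volume} is the analogue for cones of the formula of Dervan-Sz\'ekelyhidi \cite{DS} for the supremum of Perelman's entropy.

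Both theorems rest on the following description of the flow. Note that $\Sigma_t/S^1$ is a K\"ahler orbifold, with a metric $\omega_t$ in a fixed K\"ahler class.

\begin{theorem}\label{existence}
Each admissible hypersurface generates a unique maximal solution $\Sigma_t$, $0\le t<T$, of (\ref{flow0}) through admissible hypersurfaces. Moreover:
\begin{enumerate}
\item[(i)] $T<\infty$, and $\Sigma_t$ shrinks to $o$ as $t\to T$.
\item[(ii)] $\frac{d}{dt}Q(\Sigma_t)\ge0$, with equality if and only if $\Sigma_t$ is a Calabi-Yau link.
\item[(iii)] The gradient and the Laplacian of the Ricci potential of $\omega_t$, and hence the scalar curvature of $\omega_t$, are bounded uniformly on $[0,T)$.
\end{enumerate}
\end{theorem}

On potentials the flow is a parabolic Monge-Amp\`ere equation whose speed is the power $1/m$ of the Ricci density. The power $-1$, with the opposite sign, gives the inverse Monge-Amp\`ere flow of \cite{CHT}; see \cite{K} for its smooth convergence. The self-similar solutions of our flow are the weighted solitons which correspond to Ricci-flat cones in \cite{AC}, \cite{L2}.

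\medskip
The paper is organized as follows. In Section \S2 we write the flow in terms of potentials and identify its solitons. Section \S3 contains the a priori estimates. Theorems \ref{existence}, \ref{volume} and \ref{convergence} are proved in Sections \S4, \S5 and \S6, and Section \S7 lists some questions.

\section{The Fefferman flow and its solitons}

\subsection{Potentials}

Let $E$ be the generator of the ${\bf R}_+$ action, normalized by $\mathcal{L}_E\mu=\mu$. Let $M=Y^*/\C^*$, a compact orbifold of dimension $n$. Tensors on $M$ are identified with their pull-backs to $Y^*$, and local computations take place in uniformizing charts.

An admissible hypersurface is the zero set of a unique $S^1$-invariant function $\phi$ with $E\phi=1$. Strict pseudoconvexity says that $\omega=\omega_\phi=dd^c\phi$ is a K\"ahler form on $M$. We write $\cH$ for the convex set of these potentials. The difference of two potentials is a function on $M$, and $\|\cdot\|$ denotes its supremum norm. The domain $D=\{\phi<0\}$ shrinks when $\phi$ increases. For a top degree form $\alpha$ on $M$ we put $\int\alpha=\int_\Sigma d^c\phi\wedge\alpha$, which does not depend on $\phi$.

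Define a volume form $\nu=\nu_\phi$ and a positive function $F=F(\phi)$ on $M$ by
\[
\mu=e^\phi\,d\phi\wedge d^c\phi\wedge\nu,\qquad F^m=\omega^n/\nu,
\]
and set $\ell=\log F$. There are local holomorphic coordinates $(z,\zeta)$ in which $\phi=\zeta+\bar\zeta+\phi_{\rm loc}(z)$ and $\mu$ is $e^{\zeta+\bar\zeta}|f(z)|^2$ times Lebesgue measure, with $f$ holomorphic. Hence $\nu_{\phi+\psi}=e^{-\psi}\nu_\phi$ and
\begin{equation}\label{ricci}
R_{i\bar j}=g_{i\bar j}-m\,\ell_{i\bar j}=g_{i\bar j}-m\frac{F_{i\bar j}}{F}+m\frac{F_iF_{\bar j}}{F^2}.
\end{equation}
Thus $m\ell$ is the Ricci potential of $\omega$. The function $w=\phi/F$ satisfies (\ref{norm}), so
\[
V=\int\nu,\qquad A=\int F^{-N}\omega^n=\int F\nu,
\]
and the Fefferman flow is the strictly parabolic equation
\begin{equation}\label{flow}
\dot\phi=mF(\phi).
\end{equation}
It has a unique smooth solution for a short time, depending continuously on the initial data. By H\"older's inequality, $(2\pi)^NQ\le\int\omega^n$, which is a constant.

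We write $\Delta=g^{i\bar j}\pl_i\pl_{\bar j}$ and $\na a\cdot\na b={\rm Re}\,g^{i\bar j}a_ib_{\bar j}$. Subscripts denote covariant derivatives, and repeated indices are summed in a unitary frame. Along (\ref{flow}),
\begin{equation}\label{basic}
\dot g_{i\bar j}=mF_{i\bar j},\qquad\dot\nu=-mF\nu,\qquad\dot F=F(\Delta F+F).
\end{equation}

\subsection{Holomorphic vector fields and solitons}

We recall a result of Futaki \cite{Fu}. By (\ref{ricci}), the self-adjoint operator $\mathsf{L}\eta=\Delta\eta-m\,\ell_i\eta_{\bar i}$ on $L^2(\nu)$ satisfies the Bochner identity
\[
\int|\eta_{\bar i\bar j}|^2\nu=\int\big(|\mathsf{L}\eta|^2-|\bar\pl\eta|^2\big)\nu.
\]
Hence the nonzero eigenvalues of $-\mathsf{L}$ are at least $1$, and for real $\eta$,
\begin{equation}\label{poincare}
\int|\na\eta|^2\nu\ \ge\ \int\eta^2\nu-\frac1V\Big(\int\eta\,\nu\Big)^2,
\end{equation}
with equality if and only if $\eta_{\bar i\bar j}=0$. Let $\fk_\phi$ be the finite-dimensional space of real functions with $\eta_{\bar i\bar j}=0$ and $\int\eta\,\nu=0$. Its elements satisfy $\mathsf{L}\eta=-\eta$. Taking imaginary parts gives
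\begin{equation}\label{poisson}
{\rm Im}\,(F_i\eta_{\bar i})=0,\qquad\eta\in\fk_\phi.
\end{equation}

A real function $\eta$ with $\eta_{\bar i\bar j}=0$ determines a real vector field $W_\eta$ on $Y^*$, commuting with $\C^*$, by the conditions
\[
W_\eta\phi=\eta,\qquad(JW_\eta)\phi=0,\qquad W_\eta a=\na\eta\cdot\na a\quad\hbox{for }a\in C^\infty(M).
\]
Its $(1,0)$ part is $\frac12(\eta^i\pl_i+(\eta-\eta^i\phi_i)\pl_\zeta)$, where $\eta^i=g^{i\bar j}\eta_{\bar j}$. So $W_\eta$ is holomorphic, and $W_1=E$. Its divergence with respect to $\mu$ is a pluriharmonic function on $M$, hence a constant. Differentiating $V$ along $W_\eta$ shows that this constant is $V^{-1}\int\eta\,\nu$.

Let $G$ be the group of biholomorphisms of $Y^*$ which commute with $\C^*$ and preserve $\mu$. It acts on $\cH$ by pull-back, preserving $Q$, the distance $\|\cdot\|$ and the equation (\ref{flow}). We have just seen that $\exp W_\eta\in G$ for $\eta\in\fk_\phi$.

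We call $\phi$ a {\it soliton} if $F_{\bar i\bar j}=0$. In that case, put $\bar F=A/V$ and $g_\tau=\exp(\tau W_{m(F-\bar F)})\in G$. Since $F(g^*\phi)=g^*F(\phi)$ for $g\in G$, we have
\begin{equation}\label{selfsimilar}
\pl_\tau\,g_\tau^*\phi=m\big(F(g_\tau^*\phi)-\bar F\big).
\end{equation}
Moreover, $g_\tau$ commutes with $\exp W_\eta$ for every $\eta\in\fk_\phi$. Indeed, the flow of $JW_F$ preserves $\phi$, and it preserves $\eta$ by (\ref{poisson}). It therefore preserves $W_\eta$, and since both fields are holomorphic, $[W_F,W_\eta]=0$.

\begin{lemma}\label{link}
A potential $\phi$ is a soliton if and only if $\Sigma=\{\phi=0\}$ is a Calabi-Yau link. The radius function can then be chosen so that $r\pl_r=2N\,W_{F/\bar F}$.
\end{lemma}

\pf{Lemma \ref{link}} For a K\"ahler cone metric, $\psi=\log r^{2N}$ satisfies $(dd^c\psi)^N=0$, so
\begin{equation}\label{conevolume}
(dd^cr^2)^N=N^{-N}e^\psi\,d\psi\wedge d^c\psi\wedge(dd^c\psi)^n.
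\end{equation}

Suppose that $\phi$ is a soliton and put $R=W_{F/\bar F}$. Then $\mathcal{L}_R\mu=\mu$. Since $R\phi$ is bounded below by a positive constant, we can define $\psi$ on $Y^*$ by $\psi|_\Sigma=0$ and $R\psi=1$. The field $JR$ is tangent to $\Sigma$, so $(JR)\psi=0$. Hence $R$ and $JR$ lie in the kernel of $dd^c\psi$, which is positive on the Levi distributions of the level sets. Thus $r^2=e^{\psi/N}$ defines an $S^1$-invariant K\"ahler cone metric. Along $\Sigma$ we have $d\psi=\bar F\,dw$, so (\ref{norm}) and (\ref{conevolume}) give (\ref{CY}) there. Both sides of (\ref{CY}) scale in the same way under $R$, so it holds everywhere.

Conversely, let $\Sigma$ be a Calabi-Yau link and put $R=r\pl_r/2N$. This field is holomorphic and commutes with $\C^*$. By (\ref{norm}) and (\ref{conevolume}), $d\psi=c'F^{-1}d\phi$ along $\Sigma$ for a constant $c'$. Hence $R^{1,0}\phi=F/2c'$ on $\Sigma$, and by invariance on $Y^*$. Applying $\bar\pl$ shows that $g^{i\bar j}F_{\bar j}\pl_i$ is a multiple of the projection of $R^{1,0}$ to $M$, so it is holomorphic. Q.E.D.

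\subsection{Monotonicity}

\begin{lemma}\label{monotone}
Along the flow, $\dot Q\ge0$, with equality exactly at solitons. Furthermore,
\begin{equation}\label{voldecay}
\frac{d}{dt}V^{1/m}=-\big((2\pi)^NQ\big)^{1/m}.
\end{equation}
\end{lemma}

\pf{Lemma \ref{monotone}} By (\ref{basic}), $\dot V=-mA$, which gives (\ref{voldecay}). Next,
\[
\int F\Delta F\,\nu=\int F^{-N}\Delta F\,\omega^n=N\int|\na F|^2\nu,
\]
so that $\dot A=N\int(|\na F|^2-F^2)\nu$. Therefore
\[
\frac{d}{dt}\log Q=\frac{mN}{A}\Big(\int|\na F|^2\nu-\int F^2\nu+\frac{A^2}{V}\Big),
\]
and we conclude by (\ref{poincare}). Q.E.D.

\section{Estimates for the Fefferman flow}

\subsection{Estimates for the Ricci potential}

We bound the gradient and the Laplacian of the Ricci potential by the maximum principle. This follows Perelman's approach to the K\"ahler-Ricci flow \cite{ST}, and we use a heat operator with drift as in \cite[\S3]{PSSW}. Here the nonlinearity in (\ref{flow}) supplies good terms, and no bound on the Ricci potential itself is required. Set
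\[
h=\frac1F,\qquad P=\Delta F+F,\qquad\gamma=\frac{|\na F|^2}{F},\qquad\Box=\pl_t-F\Delta-2\na F\cdot\na.
\]

\begin{lemma}\label{evolution}
The following identities hold along the flow:
\begin{enumerate}
\item[(i)] $\Box h=-1$;
\item[(ii)] $\Box P=P^2-m|F_{i\bar j}|^2$;
\item[(iii)] $\Box\gamma=-|F_{ij}|^2-|F_{i\bar j}|^2+2\gamma P-m\gamma^2$;
\item[(iv)] $\Box(P-m\gamma)=(P-m\gamma)^2+m|F_{ij}|^2$.
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{evolution}} Since $\dot F=FP$, part (i) is immediate. Part (ii) follows from $\dot P=\Delta(FP)+FP-m|F_{i\bar j}|^2$. For (iii), compute
\begin{align*}
\pl_t|\na F|^2&=-mF_{i\bar j}F_{\bar i}F_j+2F\,\na F\cdot\na\Delta F+(2\Delta F+4F)|\na F|^2,\\
\Delta|\na F|^2&=|F_{ij}|^2+|F_{i\bar j}|^2+2\na F\cdot\na\Delta F+R_{i\bar j}F_{\bar i}F_j.
\end{align*}
By (\ref{ricci}), the terms $F_{i\bar j}F_{\bar i}F_j$ cancel in
\[
(\pl_t-F\Delta)|\na F|^2=F\big(-|F_{ij}|^2-|F_{i\bar j}|^2+2\gamma\Delta F+3\gamma F-m\gamma^2\big).
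\]
The left hand side equals $F\Box\gamma+\gamma F^2$, which proves (iii). Part (iv) follows from (ii) and (iii). Q.E.D.

\medskip
The quantities
\[
p=\gamma h=|\na\ell|^2,\qquad q=Ph=-\pl_th
\]
do not change when a constant is added to $\phi$.

\begin{proposition}\label{bounds}
There is a constant $\Lambda$ such that, for as long as the flow exists,
\begin{equation}\label{Lambda}
p\le\Lambda,\qquad|q|\le\Lambda.
\end{equation}
It can be chosen uniformly for initial data in a compact subset of $\cH$, in the $C^\infty$ topology.
\end{proposition}

\pf{Proposition \ref{bounds}} At a spatial critical point of a product $ah$ we have $\na a=a\na\ell$. By Lemma \ref{evolution}(i), at such a point,
\begin{equation}\label{product}
\Box(ah)=h\,\Box a+a(2p-1).
\end{equation}
Take first $a=\gamma$. At a positive spatial maximum of $p$, since $m-2=n$,
\[
F\,\Box p=-|F_{ij}|^2-|F_{i\bar j}-\gamma g_{i\bar j}|^2+\gamma F.
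\]
The condition $\na p=0$ reads
\[
F_{ij}F_{\bar j}+(F_{i\bar j}-\gamma g_{i\bar j})F_j=\gamma F_i.
\]
So the two squares add up to at least $\gamma^2/2$, and $\Box p\le\gamma(1-p/2)$. Hence $p\le\max(2,\max p(0))$.

Take next $a=P$. We have $n|F_{i\bar j}|^2\ge(\Delta F)^2=F^2(q-1)^2$. At a spatial maximum of $q$, (\ref{product}) therefore gives
\[
\Box q\le F\Big(q^2-\frac mn(q-1)^2+q(2p-1)\Big).
\]
Since $m>n$ and $p$ is bounded, this is negative for large $q$. Thus $q$ is bounded above.

Finally, $\max h$ is nonincreasing by Lemma \ref{evolution}(i), and $\min(P-m\gamma)$ is nondecreasing by Lemma \ref{evolution}(iv). So $q\ge(P-m\gamma)h$ is bounded below. Q.E.D.

\medskip
Integrating $|\pl_th|\le\Lambda$ at a fixed point of $M$, we obtain for $s>0$ the pointwise inequality
\begin{equation}\label{harnack}
\phi_{t+s}-\phi_t\ \ge\ \frac m\Lambda\log\Big(1+\Lambda s\max\big(F(\phi_t),F(\phi_{t+s})\big)\Big).
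\end{equation}
An upper bound for the potential therefore bounds the speed.

\subsection{A smoothing lemma}

\begin{lemma}\label{smoothing}
Fix $\hat\phi\in\cH$ and constants $K$, $\Lambda$ and $0<t_1<t_2$. Consider the solutions of (\ref{flow}) on intervals $[0,t')$, with $t'\le t_2$, which satisfy (\ref{Lambda}) and
\[
\|\phi_t-\hat\phi\|\le K,\qquad K^{-1}\le F\le K.
\]
Then the potentials $\phi_t$ with $t\ge t_1$ lie in a fixed compact subset of $\cH$.
\end{lemma}

\pf{Lemma \ref{smoothing}} Write $\varphi=\phi-\hat\phi$, $\hat\omega=dd^c\hat\phi$, $u=\tr_{\hat\omega}\omega$ and $u'=\tr_\omega\hat\omega$. The Aubin-Yau inequality \cite{Y} states that
\[
\Delta\log u\ge-u^{-1}\tr_{\hat\omega}{\rm Ric}(\omega)-Cu'.
\]
We have $\dot u=m\hat\Delta F$ and $|\pl\ell|^2_{\hat\omega}\le pu$. Together with (\ref{ricci}), this gives
\[
(\pl_t-F\Delta)\log u\le F(1+m\Lambda+Cu').
\]
Also $(\pl_t-F\Delta)\varphi=F(2+u')$. For a large constant $C_1$ it follows that
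\[
(\pl_t-F\Delta)(t\log u-C_1\varphi)\le\log u-Fu'.
\]
The ratio $\omega^n/\hat\omega^n=F^me^{-\varphi}F(\hat\phi)^{-m}$ is bounded above and away from zero, so $u\le C(u')^{n-1}$. At a maximum of $t\log u-C_1\varphi$ with $t>0$, both $u'$ and $u$ are therefore bounded. Hence $u\le e^{C/t}$, and $\omega$ is uniformly equivalent to $\hat\omega$ for $t\ge t_1/2$.

For such $t$, the function $\log(\omega^n/\hat\omega^n)$ is uniformly Lipschitz in space, since $p\le\Lambda$. A bounded Laplacian and a positive H\"older right hand side give a $C^{2,\alpha}$ estimate for the complex Monge-Amp\`ere equation \cite{W}. So $\varphi$ is bounded in $C^{2,\alpha}(M)$. As $\dot\varphi$ is bounded, interpolation shows that $dd^c\varphi$ is also H\"older in time. The parabolic Schauder estimates, applied to the derivatives of (\ref{flow}), now bound all higher derivatives. Q.E.D.

\section{Proof of Theorem \ref{existence}}

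Part (ii) follows from Lemmas \ref{link} and \ref{monotone}. Part (iii) follows from Proposition \ref{bounds}, since $\Delta\ell=q-1-p$.

By (\ref{voldecay}) and the monotonicity of $Q$, the maximal time $T$ is finite. The function $\varphi_t=\phi_t-\phi_0$ is increasing in $t$, and $\min F$ is nondecreasing. If $\varphi_t$ were bounded on $[0,T)$, then $F$ would be bounded by (\ref{harnack}), and Lemma \ref{smoothing} would extend the flow past $T$. Hence $\max\varphi_t\to\infty$. Since $\omega_0+dd^c\varphi_t>0$, Green's formula bounds $\varphi_t-\max\varphi_t$ in $L^1$. So $\varphi_t\to\infty$ in measure, and $V=\int e^{-\varphi_t}\nu_0\to0$.

We claim that
\begin{equation}\label{lowerspeed}
F\ge\frac{1}{\Lambda(T-t)}.
\end{equation}
Otherwise $h>\Lambda(T-t)+c$ on an open subset of $M$, for some $t$ and some $c>0$. By (\ref{Lambda}), $h>c$ on that set at all later times. Then $\varphi$ stays bounded there, which is impossible. Integrating (\ref{lowerspeed}) gives
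\begin{equation}\label{lowerphi}
\phi_t-\phi_0\ge\frac m\Lambda\log\frac{T}{T-t},
\end{equation}
so $\Sigma_t$ shrinks to $o$. Q.E.D.

\medskip
Put $L(\phi)=-\log V(\phi)$. Since $Q$ is bounded above and below, (\ref{voldecay}) also gives
\begin{equation}\label{Lgrowth}
L(\phi_t)=m\log\frac1{T-t}+O(1).
\end{equation}

\section{Proof of Theorem \ref{volume}}

\subsection{A capacity estimate}

Fix $\phi'\in\cH$, and write $\omega'$, $\nu'$, $F'$, $D'$ for the associated objects. Let $\phi_\sigma$, $a\le\sigma\le b$, be any smooth path in $\cH$ with $\pl_\sigma\phi_\sigma>0$ and $\phi_a\ge\phi'+1$. Define
\[
B(\sigma)=\int(\pl_\sigma\phi_\sigma)^{-N}\omega_\sigma^n,\qquad\rho=\int_a^bB(\sigma)^{-1/N}d\sigma.
\]
The next lemma says, in effect, that $\rho^{-N}$ bounds the capacity of $\{\phi_b\le0\}$ in $D'$. Its proof adapts Chen's first variation argument along $\ep$-geodesics \cite{C}.

\begin{lemma}\label{capacity}
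For every $\ep'>0$ there is a smooth path $\psi_s$, $0\le s\le1$, in $\cH$ from $\phi'$ to $\phi_b$ such that
\[
\ddot\psi\ge|\na\dot\psi|^2,\qquad\dot\psi\ge\tfrac12\min(\phi_b-\phi'),\qquad\int\dot\psi_0^{-N}\omega'^n\le\rho^{-N}+\ep'.
\]
\end{lemma}

\pf{Lemma \ref{capacity}} The hypersurface $\{\phi'=0\}$ is Sasakian, and functions on $M$ are its basic functions. By Guan-Zhang \cite{GZ}, for $0<\ep\le1$ there is a unique smooth path $\psi(\cdot,\sigma)$ in $\cH$ from $\phi'$ to $\phi_\sigma$ with
\begin{equation}\label{geodesic}
\big(\pl_s^2\psi-|\na\pl_s\psi|^2\big)\,\omega_\psi^n=\ep\,\omega'^n.
\end{equation}
The linearized equation is elliptic and has no zeroth order term. So $\psi$ depends smoothly on $\sigma$, and $Z=\pl_\sigma\psi$ is bounded by $\max\pl_\sigma\phi_\sigma$.

Put $X=\pl_s\psi$ and $c=\min(\phi_\sigma-\phi')\ge1$. The path $\phi'+cs-\frac\ep2s(1-s)$ also solves (\ref{geodesic}), with smaller boundary values, so it lies below $\psi$. As $\psi$ is convex in $s$, we get $X\ge c-\ep/2\ge c/2$.

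Let $D_s=\pl_s-\na X\cdot\na$ and $D_\sigma=\pl_\sigma-\na Z\cdot\na$. Then $\pl_s\int f\omega_\psi^n=\int(D_sf)\,\omega_\psi^n$ for any function $f$, and likewise for $\sigma$. Moreover,
\[
D_\sigma X=D_sZ,\qquad(D_sX)\,\omega_\psi^n=\ep\,\omega'^n.
\]
Set $I(s,\sigma)=\int X^{-N}\omega_\psi^n$ and $\bar I(\sigma)=\int_0^1I\,ds$. These are bounded independently of $\ep$, and $\pl_sI=O(\ep)$. Since $Z=0$ at $s=0$, an integration by parts in $s$ gives
\[
\bar I'=-N\int_0^1\!\!\int X^{-N-1}(D_sZ)\,\omega_\psi^n\,ds=-N\int X^{-N-1}Z\,\omega_\psi^n\Big|_{s=1}+O(\ep).
\]
At $s=1$ we have $Z=\pl_\sigma\phi_\sigma$, and H\"older's inequality gives
\[
I\le\Big(\int X^{-N-1}Z\,\omega_\psi^n\Big)^{N/(N+1)}B^{1/(N+1)}.
\]
Hence
\[
\bar I'\le-NB^{-1/N}\bar I^{1+1/N}+O(\ep).
\]
Let $y$ solve $y'=-NB^{-1/N}y^{1+1/N}$ with $y(a)=\bar I(a)$. Then $\bar I\le y+O(\ep)$, and $(y^{-1/N})'=B^{-1/N}$ gives $y(b)\le\rho^{-N}$. So $I(0,b)\le\rho^{-N}+O(\ep)$, and we take $\psi(\cdot,b)$ with $\ep$ small. Q.E.D.

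\medskip
Along the path $\psi_s$ the function $L$ is convex, as in Berndtsson's theorem \cite{Be}. Indeed, by (\ref{poincare}), its second derivative is at least $V^{-1}\int(\ddot\psi-|\na\dot\psi|^2)\nu\ge0$. In particular,
\[
\frac1{V(\phi')}\int\dot\psi_0\,\nu'\le L(\phi_b)-L(\phi').
\]
On the other hand, by H\"older's inequality,
\[
A(\phi')=\int F'\nu'\le\Big(\int\dot\psi_0^{-N}\omega'^n\Big)^{1/m}\Big(\int\dot\psi_0\,\nu'\Big)^{N/m}.
\]
Letting $\ep'\to0$, we obtain
\begin{equation}\label{key}
2\pi\,Q(\phi')^{1/N}\le\frac{L(\phi_b)-L(\phi')}{\rho}.
\end{equation}

\subsection{The upper bound}

We use two facts about an ideal $\fa$ whose zero set is $\{o\}$. Write $|\fa|^2$ for the sum of the squared moduli of a set of generators, and $e(\fa)$ for the multiplicity. First, the log canonical threshold $\lct(\fa)$ is the supremum of the $c$ for which $|\fa|^{-2c}$ is $\mu$-integrable near $o$. Second, the mass of $(dd^c\log|\fa|^2)^N$ at $o$ is $(2\pi)^Ne(\fa)$. See \cite{D1}, \cite{GT} for these facts and for pluripotential theory on $Y$.

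Let $\fa$ be homogeneous, and choose homogeneous generators. Among them we include all monomials of degrees $j$ and $j+1$ in homogeneous generators of the coordinate ring, for a large $j$. Then $|\fa|^2$ is strictly plurisubharmonic on $Y^*$. The function $U=\log|\fa|^2$ is $S^1$-invariant, and $EU$ lies between two positive constants. So the hypersurfaces $\{U=-\sigma\}$ are admissible. Their potentials $\phi_\sigma$ satisfy $\pl_\sigma\phi_\sigma=1/EU$ on $\{U=-\sigma\}$. By Stokes' theorem,
\[
B(\sigma)=\int_{U=-\sigma}d^cU\wedge(dd^cU)^n=\int_{U<-\sigma}(dd^cU)^N\longrightarrow(2\pi)^Ne(\fa)
\]
as $\sigma\to\infty$. Also $\liminf L(\phi_\sigma)/\sigma\le\lct(\fa)$, for otherwise $e^{-cU}$ would be integrable near $o$ for some $c>\lct(\fa)$. Letting $b\to\infty$ in (\ref{key}) gives
\[
Q(\phi')\le\lct(\fa)^Ne(\fa).
\]

A valuation $v$ minimizing the normalized volume exists \cite{Bl}. It is unique up to scaling, and so it is $\C^*$-invariant \cite{XZ}. The ideals $\fa_k=\{f:v(f)\ge k\}$ are thus homogeneous. They satisfy $\lct(\fa_k)\le A_Y(v)/k$ and $e(\fa_k)/k^N\to{\rm vol}(v)$; see \cite{Bl}. Therefore
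\begin{equation}\label{upper}
Q(\phi')\le\hvol(Y,o)\qquad\hbox{for all }\phi'\in\cH.
\end{equation}

\subsection{The lower bound}

The following inequality is due to Demailly \cite{D2} at a smooth point. For isolated log terminal singularities, see Guedj-Trusiani \cite{GT} and Boucksom's appendix there. We include a proof of the case that we need.

\begin{lemma}\label{demailly}
Let $U\le0$ be plurisubharmonic on $D'$ and locally bounded away from $o$. If $e^{-U}$ is not $\mu$-integrable near $o$, then
\[
(dd^cU)^N(\{o\})\ge(2\pi)^N\,\hvol(Y,o).
\]
\end{lemma}

\pf{Lemma \ref{demailly}} For $k\ge2$, consider the holomorphic functions on $D'$ with $\int|f|^2e^{-kU}\mu<\infty$. Let $K_k$ be the Bergman function of this Hilbert space, and $\fa_k$ the ideal that it generates at $o$. By the strong Noetherian property, $K_k\le C_k|\fa_k|^2$ near $o$, as in \cite[\S4]{DK}. On a small neighborhood of $o$, H\"older's inequality gives
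\[
\infty=\int e^{-U}\mu\le\Big(\int|\fa_k|^2e^{-kU}\mu\Big)^{1/k}\Big(\int|\fa_k|^{-2/(k-1)}\mu\Big)^{1-1/k}.
\]
Hence $\lct(\fa_k)\le1/(k-1)$.

Embed $Y$ in an affine space with $o$ at the origin. Let $\pi=(\pi_1,\dots,\pi_N)$ consist of $N$ of the coordinates, and let $x$ be any coordinate. The function $H=(d\pi_1\wedge\dots\wedge d\pi_N)^l/\Omega$ is holomorphic on $Y$, by normality. On the Stein manifold $D'\cap\{xH\ne0\}$, the map $\pi$ is a bounded local biholomorphism. Let $y$ be a point of this manifold. We apply the Ohsawa-Takegoshi theorem \cite{OT} for forms of top degree $N$ times, starting from the fiber of $\pi$ through $y$. It gives a holomorphic form $f\,d\pi_1\wedge\dots\wedge d\pi_N$ with $f(y)=1$ and
\[
\int|f|^2|H|^{2/l}e^{-kU}\mu\le Ce^{-kU(y)},
\]
where $C$ does not depend on $y$. Then $xHf$ has squared norm at most $C'e^{-kU(y)}$ in $L^2(e^{-kU}\mu)$. So it extends holomorphically to $D'$, and $K_k\ge c\,|xH|^2e^{kU}$.

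As $\pi$ and $x$ vary, the functions $xH$ generate an ideal $\mathfrak{b}$, independent of $k$, whose zero set is $\{o\}$. We have shown that near $o$,
\[
\log|\fa_k|^2\ge kU+\log|\mathfrak{b}|^2-C_k.
\]
By Demailly's comparison theorem \cite{D1}, the more singular function has the larger Monge-Amp\`ere mass at $o$. Expanding by multilinearity,
\[
(2\pi)^Ne(\fa_k)\le k^N(dd^cU)^N(\{o\})+O(k^{N-1}).
\]
Finally, $\hvol(Y,o)\le\lct(\fa_k)^Ne(\fa_k)$ by Liu's theorem \cite[Theorem 27]{Liu}. Let $k\to\infty$. Q.E.D.

\medskip
Now let $\phi_t$ be a solution of the flow, and let $Q_\infty$ be the limit of $Q(\phi_t)$. Take $\phi'=\phi_0$, and fix $a<T$ with $\phi_a\ge\phi'+1$. For the path $\phi_t$, $a\le t\le b$, we have $B=m^{-N}A$ and $\dot L=mA/V$. Hence $B^{-1/N}=\dot L/(2\pi Q^{1/N})$, and
\begin{equation}\label{rhoflow}
\rho\ge\frac{L(\phi_b)-L(\phi_a)}{2\pi\,Q_\infty^{1/N}}.
\end{equation}

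Put $\lambda_b=L(\phi_b)-L(\phi')$, which tends to infinity as $b\to T$. Take the path of Lemma \ref{capacity} with $\ep'=\lambda_b^{-N-1}$, and reparametrize it linearly by $s\in[0,\lambda_b]$. By (\ref{lowerphi}), (\ref{Lgrowth}), (\ref{rhoflow}) and the convexity of $L$, for $b$ near $T$ we have
\begin{equation}\label{three}
\dot\psi\ge c,\qquad\int\dot\psi_0^{-N}\omega'^n\le(2\pi)^NQ_\infty+o(1),\qquad V(\psi_s)\ge e^{-s}V(\phi'),
\end{equation}
where $c>0$ is independent of $b$.

Define a continuous function $U_b$ on $\overline{D'}$ by setting $U_b=-s$ on $\{\psi_s=0\}$ and $U_b=-\lambda_b$ on $\{\phi_b\le0\}\cup\{o\}$. On the shell between the two ends, differentiate the identity $\psi_{-U_b(y)}(y)=0$ twice. With $U=U_b$, this gives
\[
\dot\psi\,U_{i\bar j}=\psi_{i\bar j}-\dot\psi_iU_{\bar j}-U_i\dot\psi_{\bar j}+\ddot\psi\,U_iU_{\bar j}.
\]
The right hand side is nonnegative because $\ddot\psi\ge|\na\dot\psi|^2$. Inside the shell $U_b$ equals its minimum, so it is plurisubharmonic on all of $D'$. Its total Monge-Amp\`ere mass is $\int\dot\psi_0^{-N}\omega'^n$, by Stokes' theorem. Thus (\ref{three}) says that
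\[
\frac{\phi'}{c}\le U_b\le0,\qquad\int_{D'}(dd^cU_b)^N\le(2\pi)^NQ_\infty+o(1),
\]
and that $\mu\{U_b\le-s\}\ge e^{-s}V(\phi')$ for $0\le s\le\lambda_b$.

Choose $b_j\to T$ such that $U_{b_j}$ converges in $L^1_{\rm loc}$ and almost everywhere to a plurisubharmonic function $U\ge\phi'/c$. Then $\mu\{U\le-s\}\ge e^{-s}V(\phi')$ for all $s\ge0$. So $e^{-U}$ is not integrable near $o$.

The functions $\tilde U_j=(\sup_{k\ge j}U_{b_k})^*$ decrease to $U$ and satisfy $U_{b_j}\le\tilde U_j\le0$. By the comparison principle, the total mass of $\tilde U_j$ is at most that of $U_{b_j}$. The Monge-Amp\`ere operator is continuous along this decreasing sequence, since $U$ is locally bounded away from $o$. Hence
\[
(dd^cU)^N(\{o\})\le(2\pi)^NQ_\infty.
\]
Lemma \ref{demailly} gives $Q_\infty\ge\hvol(Y,o)$, and with (\ref{upper}) we conclude that $Q_\infty=\hvol(Y,o)$.

If $Q(\Sigma)=\hvol(Y,o)$, then $Q$ is constant along the flow from $\Sigma$, so $\Sigma$ is a Calabi-Yau link. Conversely, the flow from a soliton is self-similar by (\ref{selfsimilar}), so $Q$ is constant along it and equals its limit. Q.E.D.

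\section{Proof of Theorem \ref{convergence}}

We first show that a soliton attracts all nearby solutions. We then join an arbitrary potential to the soliton by a path, and use Theorem \ref{volume} to show that the flow brings the whole path near the orbit of the soliton. The second step follows the strategy used for the K\"ahler-Ricci flow in \cite{TZ}, \cite{TZZZ}, with $Q$ in place of Perelman's entropy.

\subsection{The normalized flow}

Write $T(\phi)$ for the maximal time of the flow starting at $\phi$. If $\phi_t$ is a solution and $c$ is a constant, then $\phi_{e^{c/m}t}+c$ is a solution. So $T(\phi+c)=e^{-c/m}T(\phi)$.

By the maximum principle, the flow preserves the order of potentials. By (\ref{lowerphi}), $\phi\le\phi'$ therefore implies $T(\phi')\le T(\phi)$. It follows that $T$ is continuous for $\|\cdot\|$, and that
\begin{equation}\label{zero}
\hbox{if }T(\phi)=T(\phi'),\hbox{ then }\phi-\phi'\hbox{ vanishes somewhere on }M.
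\end{equation}

Call $\phi$ {\it normalized} if $T(\phi)=1$. For such $\phi$, set
\[
S_\tau\phi=\phi_{1-e^{-\tau}}-m\tau,\qquad\tau\ge0.
\]
Then $S_\tau$ is a semigroup on normalized potentials which commutes with $G$, and $S_\tau\phi$ solves $\pl_\tau\phi=m(F-1)$. By (\ref{selfsimilar}), a soliton is normalized exactly when $\bar F=1$, and in that case $S_\tau\phi=g_\tau^*\phi$.

From now on we fix a normalized soliton $\phi_*$. We write $F_*$, $\nu_*$, $\fk_*$ and $g_\tau$ for the associated objects. As in \cite{PSSW}, we modify the flow by the soliton vector field:
\[
\tilde S_\tau=g_{-\tau}^*S_\tau.
\]
This semigroup fixes $\phi_*$ and commutes with $\exp W_\eta$ for $\eta\in\fk_*$.

Fix a constant $\Lambda$ for which the flow from $\phi_*$ satisfies (\ref{Lambda}). Let $\cN$ be the set of normalized potentials whose flow satisfies (\ref{Lambda}) with this constant. It is invariant under $S_\tau$ and $G$.

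\begin{lemma}\label{nearby}
For each $\tau_2>0$ there are $\delta_1>0$ and $C$ with the following property. If $\phi\in\cN$ and $\ep=\|\phi-\phi_*\|\le\delta_1$, then for $0\le\tau\le\tau_2$,
\[
\|\tilde S_\tau\phi-\phi_*\|\le C\ep,\qquad\Lambda^{-1}\le F(S_\tau\phi)\le C.
\]
Moreover, for each $\tau_1>0$, the potentials $\tilde S_\tau\phi$ with $\tau_1\le\tau\le\tau_2$ lie in a compact subset of $\cH$ independent of $\phi$.
\end{lemma}

\pf{Lemma \ref{nearby}} The solution $\phi_t$ lies between the solutions $(\phi_*)_{e^{\pm\ep/m}t}\pm\ep$. For small $\ep$, this gives the first estimate on $[0,\tau_2+1]$. The bounds for $F$ then follow from (\ref{lowerspeed}) and (\ref{harnack}), and the last assertion from Lemma \ref{smoothing}. Q.E.D.

\subsection{Stability of solitons}

\begin{proposition}\label{stability}
There is $\delta>0$ such that, if $\phi\in\cN$ and $\|\phi-\phi_*\|\le\delta$, then $\tilde S_\tau\phi$ converges exponentially fast in $C^\infty$ to $k^*\phi_*$, for some $k\in G$ commuting with all $g_\tau$.
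\end{proposition}

\pf{Proposition \ref{stability}} If $\tilde S_\tau\phi=\phi_*+\eta$, then
\[
\pl_\tau\eta=m\big(F(\phi_*+\eta)-F_*\big)-m\na F_*\cdot\na\eta.
\]
The linearization at $\eta=0$ is $\pl_\tau\eta=\mathcal{D}\eta$, where
\[
\mathcal{D}\eta=F_*\big({\rm Re}\,\mathsf{L}\eta+\eta\big).
\]
This operator is self-adjoint on $L^2(F_*^{-1}\nu_*)$, with quadratic form $\int(\eta^2-|\na\eta|^2)\nu_*$. Since $F_*-1\in\fk_*$, we have $\mathcal{D}F_*=\mathcal{D}1=F_*$. The orthogonal complement of $F_*$ consists of the functions with $\int\eta\,\nu_*=0$. By (\ref{poincare}), $\mathcal{D}\le0$ on this complement, with kernel $\fk_*$.

Let $C_1$ be the constant of Lemma \ref{nearby} for $\tau_2=1$. By the above, every solution of the linear equation on $[1,\infty)$ with $\|\eta(1)\|\le C_1$ has the form
\begin{equation}\label{expansion}
\eta(\tau)=\alpha e^\tau F_*+\eta_0+\eta_1(\tau),
\end{equation}
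where $\alpha$ is a constant, $\eta_0\in\fk_*$, $\|\eta_0\|\le C_2$, and $\|\eta_1(\tau)\|\le C_2e^{-\lambda\tau}$ for $\tau\ge2$. The constants $C_2$ and $\lambda>0$ do not depend on the solution. Fix $\tau_0\ge2$ with $C_2e^{-\lambda\tau_0}\le1/4$.

We claim that if $\phi\in\cN$ and $\ep=\|\phi-\phi_*\|$ is small enough, then there is $\eta\in\fk_*$ with
\begin{equation}\label{halving}
\|\eta\|\le C_2\ep,\qquad\|\tilde S_{\tau_0}\phi-(\exp W_\eta)^*\phi_*\|\le\ep/2.
\end{equation}
Suppose that this fails for a sequence $\phi^j$ with $0<\ep_j\to0$. Put $\eta^j=(\tilde S_\tau\phi^j-\phi_*)/\ep_j$. By Lemma \ref{nearby}, these functions are bounded on bounded time intervals. They solve linear parabolic equations whose coefficients converge smoothly to those of $\mathcal{D}$ on compact subsets of $\{\tau>0\}$. So a subsequence converges to a solution of the form (\ref{expansion}).

By (\ref{zero}), each $\eta^j(\tau)$ has a zero on $M$. Hence the limit has a zero for every $\tau$, and this forces $\alpha=0$. Since
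\[
(\exp W_{\ep_j\eta_0})^*\phi_*=\phi_*+\ep_j\eta_0+O(\ep_j^2),
\]
the function $\ep_j\eta_0$ satisfies (\ref{halving}) for large $j$. This contradiction proves the claim.

We now iterate. Let $\phi^{(0)}=\phi$ and $\phi^{(i+1)}=(\exp(-W_{\eta^{(i)}}))^*\tilde S_{\tau_0}\phi^{(i)}$, where $\eta^{(i)}$ is given by (\ref{halving}) for $\phi^{(i)}$. Then
\[
\|\phi^{(i)}-\phi_*\|\le2^{-i}\ep,\qquad\|\eta^{(i)}\|\le C_22^{-i}\ep,\qquad\tilde S_{i\tau_0}\phi=k_i^*\phi^{(i)},
\]
where $k_i$ is the product of $\exp W_{\eta^{(0)}},\dots,\exp W_{\eta^{(i-1)}}$. Since $\fk_*$ is finite-dimensional, $k_i$ converges smoothly and geometrically to an element $k\in G$ commuting with all $g_\tau$.

Apply Lemma \ref{nearby} to each $\phi^{(i)}$, with $\tau_1=1$ and $\tau_2=\tau_0+1$. It shows that $\|\tilde S_\tau\phi-k^*\phi_*\|$ decays exponentially, and that all derivatives remain bounded. Interpolation gives exponential convergence in $C^\infty$. Q.E.D.

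\subsection{An energy gap}

We decrease $\delta$ so that Lemma \ref{nearby} applies with $\tau_2=1$ and $\delta_1=\delta$. Define
\[
d(\phi)=\inf_{g\in G}\|\phi-g^*\phi_*\|.
\]
This function is $G$-invariant and $1$-Lipschitz.

\begin{lemma}\label{gap}
There is $\ep_0>0$ such that $Q(\phi)\le\hvol(Y,o)-\ep_0$ for all $\phi\in\cN$ with $d(\phi)=\delta/4$.
\end{lemma}

\pf{Lemma \ref{gap}} Otherwise there are $\phi^j\in\cN$ with $d(\phi^j)=\delta/4$ and $Q(\phi^j)\to\hvol(Y,o)$. Acting by $G$, we may assume that $\|\phi^j-\phi_*\|\le\delta/2$. Lemma \ref{nearby} bounds $F$ down to $\tau=0$. So there is $\tau_1\in(0,1]$, independent of $j$, with $\|S_{\tau_1}\phi^j-\phi^j\|\le\delta/8$. By the same lemma, a subsequence of $S_{\tau_1}\phi^j$ converges smoothly to a normalized potential $\psi\in\cH$. It satisfies
\[
d(\psi)\ge\delta/8,\qquad\|\psi-\phi_*\|\le\delta,\qquad Q(\psi)=\hvol(Y,o).
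\]
By Theorem \ref{volume}, $\psi$ is a soliton, so $S_\tau\psi$ stays in the $G$-orbit of $\psi$. The bounds (\ref{Lambda}) hold at $\psi$ by passage to the limit, and hence along its flow. Thus $\psi\in\cN$, and Proposition \ref{stability} gives $d(S_\tau\psi)\to0$. But $d(S_\tau\psi)=d(\psi)>0$, a contradiction. Q.E.D.

\subsection{Conclusion}

Let $\phi\in\cH$ be arbitrary. Adding a constant dilates the hypersurface and rescales time, so we may assume that $\phi$ is normalized. For $0\le s\le1$, let $\phi^s$ be the normalized potential which differs from $(1-s)\phi_*+s\phi$ by a constant. This is a continuous path in $\cH$. By Proposition \ref{bounds}, we can choose $\Lambda$ so that the whole path lies in $\cN$.

The functions $s\mapsto Q(S_\tau\phi^s)$ are continuous, and by Theorem \ref{volume} they increase to the constant $\hvol(Y,o)$ as $\tau\to\infty$. By Dini's theorem the convergence is uniform. So there is $\tau_*$ such that
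\[
Q(S_{\tau_*}\phi^s)>\hvol(Y,o)-\ep_0\qquad\hbox{for all }s.
\]
The continuous function $s\mapsto d(S_{\tau_*}\phi^s)$ vanishes at $s=0$. By Lemma \ref{gap}, it never takes the value $\delta/4$. Hence $d(S_{\tau_*}\phi)<\delta/4$, and Proposition \ref{stability} applies to $g^*S_{\tau_*}\phi$ for some $g\in G$.

Conjugating by $g$ and shifting time, we find a normalized soliton $\phi_\infty$ in the orbit of $\phi_*$, with associated one-parameter group $g'_\tau=g\,g_\tau g^{-1}$, such that
\[
(g'_{-\tau})^*S_\tau\phi\longrightarrow\phi_\infty
\]
exponentially fast in $C^\infty$.

Let $r$ be the radius function attached to $\phi_\infty$ by Lemma \ref{link}, and put $R=r\pl_r/2N$. Then $g'_\tau=\exp(m\tau(R-E))$. With $t=1-e^{-\tau}$, it follows that
\[
(g'_{-\tau})^*S_\tau\phi=\exp(-m\tau R)^*\phi_t.
\]
The zero set of this function is the image of $\Sigma_t$ under the homothety of ratio $e^{m\tau/2N}=(1-t)^{-m/2N}$. The proof of Theorem \ref{convergence} is complete.

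\section{Further remarks and questions}

\noindent
(1) When $Y$ contains a Calabi-Yau link, Theorem \ref{convergence} shows that $(T-t)F$ is bounded. For a general Fano cone we have proved only the lower bound (\ref{lowerspeed}). Does the upper bound always hold? It would be the analogue of Perelman's $C^0$ estimate for the Ricci potential.

\medskip\noindent
(2) Theorem \ref{volume} recovers the minimum of the normalized volume from the flow. One would like to recover the minimizing valuation as well, from the rate at which holomorphic functions decay on $\Sigma_t$. In the absence of a Calabi-Yau link, one may also ask whether the rescaled hypersurfaces converge to the link of the K-polystable degeneration of $Y$.

\medskip\noindent
(3) Equation (\ref{flow0}) makes sense for any strictly pseudoconvex hypersurface surrounding an isolated log terminal singularity. Without a circle action it is only degenerate parabolic, and the results of \cite{BH}, \cite{DL} show that $Q$ can exceed the normalized volume. It would be interesting to understand the flow in that generality.

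\end{document}
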